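\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\ta}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial_\alpha}
\newcommand{\uu}{\vec u}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\sg}{\mathsf s}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Quasi-invariant measures for gravity-capillary water waves}
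\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transport of Gaussian measures by the two-dimensional periodic water wave system with surface tension, for data of any size and for as long as the solutions exist. The Gaussian random sea of linear theory is sent to a singular measure at all but countably many times. On the other hand, we construct measures of full support which are equivalent to a Gaussian in explicit nonlinear coordinates, and we prove that they are quasi-invariant. The proof carries the renormalized energy method of Gunaratnam, Oh, Tzvetkov, and Weber over to a quasilinear equation. The correction to the energy is now too singular to serve as a weight, and we absorb it into a change of variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

We consider an irrotational perfect fluid of infinite depth lying below a curve $\al\mapsto z(\al,t)\in\mathbb C$, where $z-\al$ is a function on $\T=\R/2\pi\mathbb Z$. The velocity potential $\phi$ is harmonic, periodic, and bounded. Set $\psi=\phi\circ z$ and $v=(\phi_x+i\phi_y)\circ z$. With gravity $g\ge0$ and surface tension $1$, the motion is governed by
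\begin{equation}\label{WW0}
z_t+bz_\al=v,\qquad \psi_t+b\psi_\al=\tfrac12|v|^2-g\Im z+\kappa .
\end{equation}
Here $\kappa$ is the curvature, and the real function $b$ reflects the choice of parametrization.

We parametrize with constant speed, as in \cite{HLS,AM}, and we work modulo vertical translations and constants in $\psi$. Let $\av f$ be the mean of $f$ on $\T$ and let $\Pi f=f-\av f$. If $\ta$ is the tangent angle minus its mean, the curve is given by
\begin{equation}\label{curve}
z_\al=\frac{e^{i\ta}}{\av{e^{i\ta}}},\qquad \av{z-\al}=0,\qquad \ell:=|z_\al|=|\av{e^{i\ta}}|^{-1}.
\end{equation}
Then \eqref{WW0} becomes an equation $\partial_t\uu=\X(\uu)$ for $\uu=(\ta,\psi)$:
\begin{equation}\label{WW}
\begin{cases}
\ta_t=\Pi\big(\Im (v_\al/z_\al)-b\ta_\al\big),\\
\psi_t=\Pi\big(\frac12|v|^2-g\Im z+\ell^{-1}\ta_\al-b\psi_\al\big),
\end{cases}
\end{equation}
where $b$ is determined by $b_\al=\Pi\Re(v_\al/z_\al)$ and $\av{\Re(v-bz_\al)}=0$.

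Let $H_0^r$ be the Sobolev space of complex mean-zero functions, with the real inner product $(f,h)_r=\Re\sum_{k\neq0}|k|^{2r}\widehat f(k)\overline{\widehat h(k)}$ and norm $\|\cdot\|_r$. Let $X^r$ be the space of real pairs in $H_0^{r-1/2}\times H_0^r$. The phase space $\OO^r\subset X^r$ is the open set on which $\av{e^{i\ta}}\ne0$ and $z$ is injective on $\R$. It contains overhanging waves. For large $\s$, every datum in $\OO^\s$ generates a unique maximal solution which is continuous in $\OO^\s$. This is classical \cite{AM,ABZ}, and it is also a by-product of Section \ref{SEC:proof}. We write $\DD_t$ for the set of data whose solution exists up to time $t$, and $\Phi(t):\DD_t\to\DD_{-t}$ for the flow.

Let $\mu_s$ be the law of
\[
\sum_{k\ne0}\frac{\mathfrak g_k+i\mathfrak g_k'}{|k|^s}\,e^{ik\al},
\]
where the $\mathfrak g_k,\mathfrak g_k'$ are independent standard real Gaussians. Its Cameron--Martin space is $H_0^s$. Throughout, we fix
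\begin{equation}\label{sigma}
s-1\le\s<s-\tfrac12,
\end{equation}
so that $\mu_s$ is a probability measure on $H_0^\s$.

We now introduce the coordinates in which $\mu_s$ will be used. Let $T_fh$ be Bony's paraproduct, $D=-i\dd$, and $\sg=\operatorname{sgn}D$. Set
\begin{equation}\label{Lambda}
\begin{aligned}
I_\ell\uu&=\ell^{5/4}|D|^{1/2}\dd^{-1}\ta+i\ell^{3/4}\psi,\\
\Lambda_s(\uu)&=\Big(1+\frac{4s+1}{6}\,\ell^{3/2}\,T_{\Pi b}\,\sg|D|^{-1/2}\Big)
\Big(I_\ell\uu-i\ell^{3/4}\Re T_{\bar v}(z-\al)\Big).
\end{aligned}
\end{equation}
A \emph{Gaussian chart} is a $C^1$-diffeomorphism $\Xi$ from an open set $U\subset\OO^\s$ onto an open subset of $H_0^\s$ such that $\Xi-\Lambda_s\in C^1(U;H_0^s)$. Near the state of rest, $\Lambda_s$ itself is such a chart.

\begin{theorem}\label{THM:1}
There is $s_0$ such that the following holds for every real $s\ge s_0$.

\textup{(i)} The Gaussian charts cover $\OO^\s$. There is a probability measure $\rho_s$ on $\OO^\s$, unique up to equivalence, such that $\Xi_*(\rho_s|_U)$ is equivalent to $\mu_s|_{\Xi(U)}$ for every Gaussian chart.

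\textup{(ii)} The measure $\rho_s$ is quasi-invariant under \eqref{WW}: for every $t\in\R$, the measures $\Phi(t)_*(\rho_s|_{\DD_t})$ and $\rho_s|_{\DD_{-t}}$ are equivalent.
\end{theorem}

The measure $\rho_s$ has full support, and $\rho_s(\DD_t)>0$ for all $t$ (Remark \ref{REM:pos}). Every almost sure property of $\mu_s$ thus gives a property of the nonlinear wave at time $t$. For instance, $\Xi(\uu)-I_\ell\uu$ belongs to $H^{\s+1/2}\subset\mathcal C^\s$, where $\mathcal C^\s=B^\s_{\infty,\infty}$, and $\mu_s(\mathcal C^\s)=1$. Hence $\Phi(t)\uu\in\mathcal C^{\s-1/2}\times\mathcal C^\s$ for $\rho_s$-almost every $\uu\in\DD_t$. This is half a derivative more than the Sobolev embedding provides.

The usual model of a random sea is Gaussian in the Eulerian variables. The surface is a graph $y=\eta(x)$, the trace of the potential is $\varphi(x)$, and $|D|^{1/2}\eta+i\varphi$ has law $\mu_s$. Let $\nu_s$ be the resulting measure on $\OO^\s$. This Gaussian law is invariant under the linearized Eulerian system when $g=0$, and quasi-invariant when $g>0$ by Kakutani's theorem. For the nonlinear system the opposite is true.

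\begin{theorem}\label{THM:2}
Let $s\ge s_0$. There is a Borel set $\Sigma$ with $\nu_s(\Sigma)=1$ and $\rho_s(\Sigma)=0$ which every solution visits only at isolated times. For all $t$ outside a countable set, $\Phi(t)_*(\nu_s|_{\DD_t})$ and $\nu_s$ are mutually singular.
\end{theorem}

\subsection{Remarks and comments}

(i) The study of quasi-invariance through modified energies goes back to Tzvetkov \cite{Tz} and Oh and Tzvetkov \cite{OT}. It now covers wave equations \cite{OT,GOTW}, Schr\"odinger equations \cite{PTV,ST}, and the generalized KdV equation \cite{PTV2}, among others. In these models the leading part of the equation is linear. Singularity has been proved by Coe and Tolomeo \cite{CT} for the Szeg\H o equation and by Coe \cite{Coe} for Schr\"odinger equations in high dimension. For transport and fluid equations there are the negative results of de Suzzoni and Latocca \cite{dSL} and of Nikov and Tolomeo \cite{NT}. To our knowledge, Theorem \ref{THM:1} is the first quasi-invariance theorem for a free boundary problem, or for a dispersive equation whose leading part depends on the solution.

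\smallskip\noindent
(ii) Water waves with random data have been studied, without surface tension and at small amplitude, by Deng, Ionescu, and Pusateri \cite{DIP} and by Berti, Grande, Maspero, and Staffilani \cite{BGMS}. The latter authors point to the absence of invariant or quasi-invariant measures as a difficulty of the subject. One can always produce a quasi-invariant measure by averaging an arbitrary measure along the flow, but this says nothing about the law of the solution. The content of Theorem \ref{THM:1} is that the null sets are explicit and are defined without solving the equation.

\smallskip\noindent
(iii) From Gunaratnam, Oh, Tzvetkov, and Weber \cite{GOTW} we take the scheme of the proof. One corrects the energy of the Gaussian measure, renormalizes its time derivative, confines the solution by a deterministic bound, and estimates what is left at a fixed time by a Gaussian argument. Gluing Gaussian measures along charts is due to Kuo \cite{Kuo} and Ramer \cite{Ra}, and the use of the Gaussian divergence for flows is due to Cruzeiro \cite{Cr}. Huang \cite{Hu} used Gaussian measures in Birkhoff coordinates for smoothing perturbations of KdV.

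\smallskip\noindent
(iv) On the deterministic side, the system \eqref{good} below is a paradifferential form of the linearized equations of Beale, Hou, and Lowengrub \cite{BHL}. It uses Alinhac's good unknown as in \cite{AlM,ABZ}. Removing variable coefficients with the help of the capillary dispersion is an idea from \cite{AB,BD}. We need remainders that are differentiable in the solution, for large and overhanging waves, so we give a direct derivation.

\smallskip\noindent
(v) The proofs are unchanged if the Gaussian series is multiplied by any amplitude $\eps>0$. We have not computed $s_0$. Surface tension is essential to our argument, and we make no claim about pure gravity waves.

\subsection{Organization}
Section \ref{SEC:tool} collects the tools. In Section \ref{SEC:proof} we deduce Theorem \ref{THM:1} from two propositions. The one on the construction of $\rho_s$ is proved in Section \ref{SEC:meas}, and the one on the modified energy in Section \ref{SEC:energy}. Theorem \ref{THM:2} is proved in Section \ref{SEC:sing}.

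\section{Analytic and stochastic toolbox}\label{SEC:tool}

\subsection{Paraproducts}
Let $P_j$, $j\ge0$, be Littlewood--Paley projectors with real even symbols, supported in $2^{j-1}\le|k|\le2^{j+1}$ for $j\ge1$. Set $T_fh=\sum_{j\ge4}\sum_{i\le j-4}P_if\,P_jh$. Then $T_fh$ has mean zero and $T_f$ commutes with $\sg$. Homogeneous multipliers are taken to vanish on constants. We write $O(\gamma)$ for an operator of order $\gamma$, that is, one mapping $H^r$ to $H^{r-\gamma}$ for every $r$. The following facts are standard \cite{Bony,Me}.

\begin{lemma}\label{LEM:para}
Let $\gamma>0$ and $\beta\in\R$.

\textup{(i)} $T_f=O(0)$, with norm $\les\|f\|_{L^\infty}$.

\textup{(ii)} $\|fh-T_fh-T_hf\|_{H^{r+\gamma}}\les\|f\|_{H^{\gamma+1}}\|h\|_{H^r}$ for $r>0$.

\textup{(iii)} $T_fT_h-T_{fh}$ and $T_f^*-T_{\bar f}$ are $O(-\gamma)$, with norms $\les\|f\|_{H^{\gamma+1}}\|h\|_{H^{\gamma+1}}$ and $\les\|f\|_{H^{\gamma+1}}$ respectively.

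\textup{(iv)} With remainders of norm $\les\|f\|_{H^3}$, locally uniformly in $\beta$,
\begin{align*}
|D|^\beta T_f&=T_f|D|^\beta-i\beta T_{f_\al}\sg|D|^{\beta-1}+O(\beta-2),\\
|D|^\beta T_f\dd&=(T_f\dd+\beta T_{f_\al})|D|^\beta+O(\beta-1).
\end{align*}
\end{lemma}

\subsection{Functions on the phase space}
Let $\G^\gamma$ be the class of maps $\uu\mapsto f$ which are $C^\infty$ from $\OO^r$ to $H^{r+\gamma}(\T)$ for all sufficiently large $r$. Set
\[
\A=\bigcup_{\gamma\in\R}\G^\gamma,\qquad \G^\infty=\bigcap_{\gamma\in\R}\G^\gamma .
\]
Thus $\ta\in\G^{-1/2}$, $\psi\in\G^0$, and $z-\al\in\G^{1/2}$. The class $\A$ is an algebra. Its elements that do not depend on $\al$ lie in $\G^\infty$. For $f\in\A$, the operator $T_f$ preserves every $\G^\gamma$.

Let $[h]$ be the class of $h\in\A$ modulo $\G^\infty$, and write $[z]$ for $[z-\al]$. By Lemma \ref{LEM:para}\,(iii), the rule
\[
f[h]:=[T_fh]
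\]
makes $\A/\G^\infty$ a module over $\A$, on which $\dd$ obeys the Leibniz rule. In this notation, paralinearizing is formally the same as linearizing.

\begin{lemma}\label{LEM:der}
For $f,h\in\A$ we have $[fh]=f[h]+h[f]$ and $[e^f]=e^f[f]$. If $f$ never vanishes, then $[h/f]=f^{-1}[h]-hf^{-2}[f]$.
\end{lemma}

\begin{proof}
The remainders in Lemma \ref{LEM:para} are continuous and multilinear, hence smooth. This gives the product rule, and the quotient rule follows from $h=f\cdot(h/f)$. For $E=e^f$, the product rule applied to $E_\al=f_\al E$ gives $\dd(E^{-1}[E]-[f])=0$. Finally, $\dd$ is injective on $\A/\G^\infty$.
\end{proof}

The map $z\mapsto e^{-iz}$ sends the fluid onto a Jordan domain punctured at $0$. Its boundary $\zeta=e^{-iz(\al)}$ runs clockwise. The potential becomes the real part of a holomorphic function on the Jordan domain. We call its boundary value $\Psi$, so that
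\begin{equation}\label{Psi}
\Re\Psi=\psi,\qquad \Psi_\al=\bar vz_\al .
\end{equation}
For $h\in\T$ we set
\[
\Delta_hf(\al)=\frac{f(\al+h)-f(\al)}{e^{ih}-1},\qquad k_h(\al)=\frac{\zeta_\al(\al+h)}{\Delta_h\zeta(\al)} .
\]
If $f\in C^j(\T)$, then $\Delta_hf(\al)$ is a $C^{j-1}$ function of $(\al,h)\in\T^2$. The function $\Delta_h\zeta$ never vanishes, because the curve is embedded. Also $k_0=i$.

\begin{lemma}\label{LEM:v}
The functions $\Psi$, $v$, $b$ and the components of $\X$ belong to $\A$.
\end{lemma}

\begin{proof}
We take $\Psi$ to be the boundary value of the Cauchy integral of a real density $f$:
\[
\Psi=f-\frac1{2\pi i}\int_\T k_h\,\Delta_hf\,dh .
\]
The condition $\Re\Psi=\psi$ is the double layer equation $(\frac12+K)f=\psi$, where $K$ has the kernel
\[
-\frac1{2\pi}\Im\frac{k_h}{e^{ih}-1}=\frac1{4\pi}-\frac1{2\pi}\Im\frac{k_h-k_0}{e^{ih}-1}.
\]
For integers $0\le j\le r-4$, this kernel is a smooth function of $\uu\in\OO^r$ with values in $C^j(\T^2)$. For a Jordan domain of class $C^2$, the operator $\frac12+K$ is invertible on $C^0$ \cite[Chapter 6]{Kr}. It is therefore invertible on $C^j$, and its inverse depends smoothly on $\uu$. Hence $f,\Psi\in\A$. The rest follows from \eqref{Psi} and \eqref{WW}.
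\end{proof}

Fix $m\ge3$ such that $\X:\OO^r\to X^{r-m}$ is smooth for large $r$. For $f\in\A$, let $\dot f=df[\X]$ be the derivative along the vector field, and let $D_tf=\dot f+bf_\al$. The dot preserves $\A$ and $\G^\infty$, and so acts on classes, where it obeys the Leibniz rule. On classes we set $D_t[f]=[\dot f]+b[f_\al]$.

Both equations in \eqref{WW0} hold for the dot derivative, up to terms independent of $\al$. For the second this is clear. For the first, \eqref{curve} and \eqref{WW} show that $\dot z_\al$ and $(v-bz_\al)_\al$ both have the form $(i\dot\ta+\text{constant})z_\al$. Both have mean zero and $\av{z_\al}=1$, so they are equal.

\subsection{Two Gaussian lemmas}
By \eqref{sigma}, the embedding $H_0^s\subset H_0^\s$ is Hilbert--Schmidt. The first lemma is therefore a special case of Ramer's theorem \cite{Ra}.

\begin{lemma}\label{LEM:Ramer}
Let $\mathrm{Id}+K$ be a $C^1$-diffeomorphism between open sets $V,V'\subset H_0^\s$, with $K\in C^1(V;H_0^s)$. Then it maps $\mu_s|_V$ to a measure equivalent to $\mu_s|_{V'}$.
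\end{lemma}

The second is also well known; see \cite{UZ}.

\begin{lemma}\label{LEM:div}
Let $\mu$ be the standard Gaussian measure on a finite-dimensional Euclidean space. Let $V$ be a $C^1$ vector field with $|V|\le L$ and $\|dV\|_{HS}\le L$ everywhere. Then
\[
\int\exp\Big(\frac1{2L}\big|V(y)\cdot y-\Div V(y)\big|\Big)\,d\mu(y)\le4 .
\]
\end{lemma}

\begin{proof}
For $\lambda=\pm1/(2L)$, the map $\mathrm{Id}+\lambda V$ is a diffeomorphism. Thus
\[
\int\det(1+\lambda\,dV)\,e^{-\lambda V\cdot y-\lambda^2|V|^2/2}\,d\mu=1 .
\]
We have $\log\det(1+\lambda\,dV)\ge\lambda\Div V-\sum_{j\ge2}2^{-j}/j\ge\lambda\Div V-\frac14$. Hence $\int e^{-\lambda(V\cdot y-\Div V)}d\mu\le e^{3/8}<2$. Add the two signs.
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:proof}

\subsection{Strategy of the proof}
This subsection is only a guide and is not used later. A short wave of frequency $\xi$ riding on the solution follows the Hamiltonian $\ell^{-3/2}|\xi|^{3/2}+b\xi$. Its action is conserved, which accounts for the powers of $\ell$ in \eqref{Lambda}. Its frequency oscillates, but
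\[
|\xi|\Big(1+\tfrac23\ell^{3/2}(\Pi b)\operatorname{sgn}(\xi)|\xi|^{-1/2}\Big)
\]
is conserved to higher accuracy. So the energy of $\mu_s$ should be corrected by a quadratic form of relative order $-\frac12$.

In \cite{OT,GOTW} the correction is Wick ordered and used as a weight. Here this is not possible, since the variance after Wick ordering behaves like $\sum|k|^{-1}$. We instead write the corrected energy as a square $\frac12\|w\|_s^2$ and let $w$ be Gaussian. The equation becomes $\dot w=Aw+R$, with $A$ skew-adjoint in $H^s_0$ and $R$ gaining one derivative.

The time derivative $(R,w)_s$ of the energy can still diverge logarithmically on typical samples. Its counterterm is the divergence of the vector field, and the difference of the two is exponentially integrable. Since the argument takes place at a fixed time, we only differentiate the vector field. This matters because the derivative of a quasilinear flow loses regularity.

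\subsection{Statements of key results}

\begin{proposition}[Modified energy]\label{PROP:NF}
There is $r_0$ with the following property. For every $s\in\R$ there are maps $w(\uu)$, $R(\uu)$ and linear operators $A(\uu)$ such that
\begin{equation}\label{NF}
\dot w=Aw+R
\end{equation}
and the following hold, with bounds that are locally uniform in $s$.

\textup{(a)} For $r\ge r_0$, the maps $w-I_\ell\uu$, $w-\Lambda_s$, and $R$ are smooth from $\OO^r$ to $H_0^{r+1/2}$, $H_0^{r+1}$, and $H_0^{r+1}$ respectively.

\textup{(b)} For every $r\in\R$, the map $A$ is smooth from $\OO^{r_0}$ to $\mathcal L(H_0^r,H_0^{r-3/2})$. For smooth $h$,
\[
(Ah,h)_s=0,\qquad |(Ah,h)_r|\le C_r(\uu)\|h\|_r^2,
\]
where $C_r$ is locally bounded on $\OO^{r_0}$.
\end{proposition}

We enlarge $r_0$ so that $\X:\OO^r\to X^{r-m}$ is smooth for $r\ge r_0$. We take $s_0\ge r_0+m+1$ and set $\s_0=\s-m\ge r_0$.

\begin{proposition}[Construction of the measure]\label{PROP:chart}
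Part \textup{(i)} of Theorem \ref{THM:1} holds. Moreover, around each $\uu_*\in\OO^\s$ there is a Gaussian chart $\Xi$ as follows. Its image is a ball $B_{4\delta}\subset H_0^\s$ centered at a trigonometric polynomial $y_\flat$, and $\Xi(\uu_*)$ lies in the concentric ball $B_\delta$. In this chart, \eqref{WW} is equivalent to
\begin{equation}\label{yeq}
\partial_ty=F(y):=A(y)y+R(y),
\end{equation}
where $A(y)$ is skew-adjoint for $(\cdot,\cdot)_s$. Uniformly on $B_{4\delta}$, and for $r\in\{\s_0,\s\}$,
\begin{gather}
\|A(y)h\|_{\s-\frac32}\les\|h\|_\s,\qquad |(A(y)h,h)_r|\les\|h\|_r^2,\label{A1}\\
\|dA(y)[e]\,h\|_{\s-\frac32}\les\|e\|_{\s_0}\|h\|_\s,\label{A2}\\
\|R(y)\|_{\s+1}\les1,\qquad\|dR(y)[e]\|_{r+1}\les\|e\|_r .\label{A3}
\end{gather}
\end{proposition}

Fix such a chart. Let $\pi_N$ be the projection onto the frequencies $0<|k|\le N$, with range $\mathcal E_N$, and let $N$ exceed the degree of $y_\flat$. For $y\in\mathcal E_N\cap B_{4\delta}$, define
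\[
G_N(y)=(F(y),y)_s-\Div_{\mathcal E_N}(\pi_NF)(y).
\]

\begin{proposition}[Renormalized energy estimate]\label{PROP:G}
There are $\lambda>0$ and $C_0>1$, independent of $N$, such that
\[
\int\mathbf 1_{B_{2\delta}}(\pi_Ny)\,e^{\lambda|G_N(\pi_Ny)|}\,d\mu_s(y)\le C_0 .
\]
\end{proposition}

\begin{proof}
Consider first the contribution of $A(y)y$. Skew-adjointness gives $(A(y)y,y)_s=0$, and it shows that the real trace of $\pi_NA(y)$ on $\mathcal E_N$ vanishes. What remains is
\[
-\sum_e\big(dA(y)[e]\,y,\,e\big)_\s,
\]
where $e$ runs over $|k|^{-\s}e^{ik\al}$ and $i|k|^{-\s}e^{ik\al}$ for $0<|k|\le N$. By \eqref{A2}, each term is $\les\|e\|_{\s_0}\|e\|_{\s+3/2}=|k|^{3/2-m}$. Since $m\ge3$, the sum is bounded uniformly in $N$.

For $R$, take a smooth function $\chi$ of $\|y-y_\flat\|_\s^2$ which equals $1$ on $B_{2\delta}$ and vanishes outside $B_{3\delta}$. Set $V=\pi_N(\chi R)$ on $\mathcal E_N$. Since $s\le\s+1$, \eqref{A3} gives $\|V\|_s\les1$ and $\|dV[e]\|_s\les\|e\|_\s$. With respect to $(\cdot,\cdot)_s$, we therefore have
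\[
\|dV\|_{HS}^2\les\sum_{k\neq0}|k|^{2(\s-s)}<\infty .
\]
Lemma \ref{LEM:div} completes the proof.
\end{proof}

\begin{proposition}\label{PROP:local}
There are $t_*,\vartheta,C>0$ such that \eqref{yeq} has a unique solution $\phi_t(y_0)\in C([-t_*,t_*];B_{4\delta})$ for each $y_0\in B_\delta$. The map $(t,y_0)\mapsto\phi_t(y_0)$ is Borel. For $|t|\le t_*$ and every Borel set $E\subset H_0^\s$,
\begin{equation}\label{local}
\mu_s\big(\{y_0\in B_\delta:\phi_t(y_0)\in E\}\big)\le C\mu_s(E)^\vartheta .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: deterministic bounds.} Let $y_N$ solve $\partial_ty_N=\pi_NF(y_N)$ with $y_N(0)=\pi_Ny_0\in B_\delta$. While $y_N\in B_{4\delta}$, both $(F(y_N),y_N)_\s$ and $(F(y_N),y_\flat)_\s$ are bounded, by \eqref{A1} and \eqref{A3}. So $y_N$ stays in $B_{2\delta}$ up to a time $t_*$ independent of $N$ and $y_0$, and
\begin{equation}\label{norm}
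\|y_N(t)\|_\s^2\le\|y_0\|_\s^2+C|t| .
\end{equation}
For $y,y'\in B_{4\delta}$, the bounds \eqref{A1}--\eqref{A3} give
\[
|(F(y)-F(y'),y-y')_{\s_0}|\les\|y-y'\|_{\s_0}^2,\qquad\|(1-\pi_N)F(y)\|_{\s_0}\les N^{-3/2}.
\]
By Gronwall's inequality, solutions with values in $B_{4\delta}$ are unique, and $y_N$ converges in $H_0^{\s_0}$, uniformly in $t$ and $y_0$. The limit $\phi_t(y_0)$ is a solution, is Borel in $(t,y_0)$, and is weakly continuous in $H_0^\s$. By \eqref{norm} it is strongly continuous at $t=0$. Restarting the construction at any other time gives strong continuity there.

\emph{Step 2: evolution of the measure.} Set $\phi_t^N(y_0)=y_N(t)+(1-\pi_N)y_0$. For a Borel set $E'\subset B_\delta$ of positive measure, let $\mathfrak m(t)=\mu_s(\phi_t^N(E'))$. Liouville's formula on $\mathcal E_N$ and Fubini's theorem give
\[
\mathfrak m'(t)=-\int_{\phi_t^N(E')}G_N(\pi_Ny)\,d\mu_s(y).
\]
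By Step 1, $\pi_Ny\in B_{2\delta}$ on the domain of integration. Jensen's inequality and Proposition \ref{PROP:G} then yield
\[
|\mathfrak m'|\le\lambda^{-1}\mathfrak m\log(C_0/\mathfrak m).
\]
Integrating, we find $\mathfrak m(0)\le C_0(\mathfrak m(t)/C_0)^\vartheta$ with $\vartheta=e^{-t_*/\lambda}$. Taking $E'=(\phi_t^N)^{-1}(E)$ proves \eqref{local} for $\phi_t^N$, uniformly in $N$.

\emph{Step 3: the limit.} We have $\phi_t^N(y_0)\to\phi_t(y_0)$ in $H_0^{\s_0}$. Fatou's lemma gives \eqref{local} for open subsets of $H_0^{\s_0}$. Outer regularity extends it to all Borel subsets of $H_0^{\s_0}$, and these include the Borel subsets of $H_0^\s$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}
Part (i) is contained in Proposition \ref{PROP:chart}. For (ii), cover $\OO^\s$ by countably many sets $U_j=\Xi_j^{-1}(B_{\delta_j})$ of the above kind, with existence times $t_j$. Proposition \ref{PROP:local} gives local existence and uniqueness for \eqref{WW}. Together with (i), it also shows that $U_j\cap\Phi(\tau)^{-1}(E)$ is $\rho_s$-null whenever $E$ is $\rho_s$-null and $|\tau|\le t_j$.

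Let $\uu\in\DD_t$. Its trajectory up to time $t$ is compact, so finitely many $U_j$ cover it. Hence there are $n$ and $j_0,\dots,j_{n-1}$ with
\[
|t|/n\le t_{j_i}\quad\text{and}\quad\Phi(it/n)\uu\in U_{j_i}\qquad(0\le i<n).
\]
There are countably many such itineraries. Each defines a Borel set on which $\Phi(t)$ is a composition of $n$ Borel maps under which null sets have null preimages. Thus $\DD_t$ and $\Phi$ are Borel, jointly with $t$, and
\[
\Phi(t)_*(\rho_s|_{\DD_t})\ll\rho_s|_{\DD_{-t}} .
\]
The same statement for $\Phi(-t)=\Phi(t)^{-1}$ gives the converse. \qed

\begin{remark}\label{REM:pos}\rm
At the state of rest we may take $y_\flat=\Xi(0)=0$, and then $R(0)=0$. Thus $|(F(y),y)_\s|\les\|y\|_\s^2$ in Step 1. It follows that $\DD_t$ contains a neighborhood of $0$ for every $t$.
\end{remark}

\section{Construction of the measure}\label{SEC:meas}

We prove Proposition \ref{PROP:chart}, assuming Proposition \ref{PROP:NF}.

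Fix $\uu_*\in\OO^\s$ and let $\ell_*=\ell(\uu_*)$. The linear map $I_{\ell_*}$ is an isomorphism from $X^r$ to $H_0^r$. By Proposition \ref{PROP:NF}\,(a),
\[
dw(\uu_*)=I_{\ell_*}+\mathcal K,
\]
where $\mathcal K$ is the sum of a rank one operator, coming from $d\ell$, and an operator gaining half a derivative. So $\mathcal K:X^r\to H_0^r$ is compact for $r=\s_0$ and for $r=\s$. If $N_0$ is large and $K=-\pi_{N_0}\mathcal K\pi_{N_0}$, then $\mathcal K+K$ is small in both operator norms. By the inverse function theorem,
\[
\Xi(\uu)=w(\uu)+K\uu
\]
is a diffeomorphism near $\uu_*$ at both levels of regularity. The two inverses agree on a small ball of $H_0^\s$. Since $\Xi-\Lambda_s$ is smooth with values in $H_0^{\s+1}\subset H_0^s$, the map $\Xi$ is a Gaussian chart.

By \eqref{NF}, we have
\[
\dot\Xi=A\Xi+\big(R+K\X-AK\uu\big).
\]
The bracket is smooth from $\OO^r$ to $H_0^{r+1}$ for $r\ge r_0$. We compose it and $A$ with $\Xi^{-1}$, and call the results $R(y)$ and $A(y)$. A solution of either \eqref{WW} or \eqref{yeq} that is continuous at level $\s$ is $C^1$ at level $\s_0$. The chain rule at that level shows that the two equations are equivalent.

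The derivatives of $\Xi^{-1}$ are locally bounded at both levels. Hence \eqref{A1}--\eqref{A3} follow from Proposition \ref{PROP:NF} on a ball of some radius $5\delta$ around $\Xi(\uu_*)$. We choose $y_\flat$ at distance less than $\delta$ from $\Xi(\uu_*)$ and restrict the chart.

It remains to define the measure. If $\Xi$ and $\Xi'$ are any two Gaussian charts, then
\[
\Xi'\circ\Xi^{-1}=\mathrm{Id}+(\Xi'-\Xi)\circ\Xi^{-1}
\]
satisfies the hypotheses of Lemma \ref{LEM:Ramer}. The two charts therefore define the same null sets on their common domain. Choose a countable cover by Gaussian charts $(U_j,\Xi_j)$, and let $\rho_s$ be the normalization of
\[
E\longmapsto\sum_j2^{-j}\mu_s\big(\Xi_j(E\cap U_j)\big).
\]
This measure has the property stated in Theorem \ref{THM:1}\,(i), and that property determines its null sets. \qed

\section{The modified energy}\label{SEC:energy}

In this section we prove Proposition \ref{PROP:NF}.

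\subsection{Paralinearization of the Cauchy integral}
Let $P_+$ be the projection onto positive frequencies.

\begin{lemma}\label{LEM:hol}
The class $\Omega=[\Psi]-\bar v[z]$ satisfies $P_+\Omega=0$.
\end{lemma}

\begin{proof}
Set $q_h=\Delta_h\Psi/\Delta_h\zeta$. For fixed $\al$, this is the value at $\zeta(\al+h)$ of a function that is holomorphic in the Jordan domain and H\"older continuous on its closure. Cauchy's theorem gives $\int_\T q_h\,\zeta_\al(\cdot+h)\,dh=0$.

We apply Lemma \ref{LEM:der} for each $h$. The remainders are multilinear in $\Delta_h\Psi$, $\Delta_h\zeta$, $1/\Delta_h\zeta$, and $\zeta_\al(\cdot+h)$. These are smooth functions of $\uu\in\OO^r$ with values in $C^j(\T^2)$ for $j\le r-C$, so the remainders can be integrated in $h$. We obtain
\begin{equation}\label{cauchy}
\int_\T\Big(T_{k_h}\Delta_h\Psi-T_{k_hq_h}\Delta_h\zeta+T_{q_h}\zeta_\al(\cdot+h)\Big)\,dh\in\G^\infty .
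\end{equation}

Let $f_h$ be one of $k_h$, $k_hq_h$, $q_h$. Write $f_h=\sum_jf^{(j)}e^{-ijh}$ and $f^+=\sum_{j\ge0}f^{(j)}$. At a frequency $k>0$, the symbol of $\Delta_h$ is $\sum_{0\le j<k}e^{ijh}$. So, for $p\in\A$,
\begin{align*}
\frac1{2\pi}\int_\T T_{f_h}p(\cdot+h)\,dh&=\sum_jT_{f^{(j)}}\mathbf 1_{\{D=j\}}p,\\
\frac1{2\pi}P_+\int_\T T_{f_h}\Delta_hp\,dh&=T_{f^+}P_+p-\sum_{j\ge0}T_{f^{(j)}}\mathbf 1_{\{0<D\le j\}}p .
\end{align*}
On $\OO^r$ we have $\|f^{(j)}\|_{L^\infty}\les(1+|j|)^{C-r}$ and $\|\mathbf 1_{\{|D|\le|j|\}}p\|_{H^{r+\gamma}}\les(1+|j|)^{C+\gamma}$. For large $r$, both series are thus continuous bilinear expressions with values in $H^{r+\gamma}$. They belong to $\G^\infty$, and \eqref{cauchy} gives
\[
P_+\big(k^+[\Psi]-(kq)^+[\zeta]\big)=0 .
\]

To compute the coefficients we use the identity
\[
f^+=\frac12f_0-\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T\frac{f_h}{e^{ih}-1}\,dh,
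\]
which is checked on exponentials. Suppose $f_h=k_hQ(\zeta(\al+h))$ with $Q$ holomorphic. The curve runs clockwise, so Plemelj's formula shows that the principal value is $-\pi iQ(\zeta(\al))$. Hence $f^+=iQ(\zeta(\al))$. This gives $k^+=i$ and $(kq)^+=i\Psi_\al/\zeta_\al$. Finally, $[\zeta]=-i\zeta[z]$ and $\zeta_\al=-i\zeta z_\al$, so that $(\Psi_\al/\zeta_\al)[\zeta]=\bar v[z]$.
\end{proof}

\subsection{The good unknowns}
Define
\[
n=\Im T_{\bar z_\al}(z-\al)\in\G^{1/2},\qquad\omega=\psi-\Re T_{\bar v}(z-\al)\in\G^0 .
\]

\begin{lemma}\label{LEM:good}
We have $n-\ell^2\dd^{-1}\ta\in\G^{3/2}$. There is a real $a_0\in\A$ such that, modulo $\G^\infty$,
\begin{equation}\label{good}
\dot n+T_bn_\al+T_{b_\al}n=|D|\omega,\qquad\dot\omega+T_b\omega_\al=\ell^{-3}n_{\al\al}-T_{a_0}n .
\end{equation}
\end{lemma}

\begin{proof}
We compute in $\A/\G^\infty$, and use $n$ and $\omega$ for their classes.

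Write $[z]=z_\al(\tau_1+i\tau_2)$ with real $\tau_1,\tau_2$. Then $n=\ell^2\tau_2$. Comparing $\dd[z]$ with $[z_\al]=iz_\al[\ta]$, we find
\begin{equation}\label{tau}
\dd\tau_1=\ta_\al\tau_2,\qquad[\ta]=\dd\tau_2+\ta_\al\tau_1 .
\end{equation}
The class $\tau_1$ has a representative in $\G^{1/2}$, and the first claim follows.

The first equation in \eqref{WW0} gives
\begin{equation}\label{kin}
D_t[z]=[v]-z_\al[b],\qquad D_tz_\al=v_\al-b_\al z_\al .
\end{equation}
By \eqref{Psi}, we have $\Re\Omega=\omega$ and $\dd\Omega=z_\al[\bar v]-\bar v_\al[z]$. Lemma \ref{LEM:hol} gives $\Im\dd\Omega=-|D|\omega$. Since $n=\Im(\bar z_\al[z])$, we conclude that
\[
D_tn+b_\al n=\Im\big(\bar v_\al[z]+\bar z_\al[v]\big)=-\Im\dd\Omega=|D|\omega .
\]

The second equation in \eqref{WW0} gives
\[
D_t[\psi]+\psi_\al[b]=\Re(\bar v[v])-g\Im[z]+\ell^{-1}\dd[\ta].
\]
We subtract $D_t\Re(\bar v[z])$ and use \eqref{kin}. Since $\psi_\al=\Re(\bar vz_\al)$, the terms with $[v]$ and $[b]$ cancel. With $Z=(D_t\bar v-ig)z_\al\in\A$, we are left with
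\[
D_t\omega=\ell^{-1}\dd[\ta]-(\Re Z)\tau_1+(\Im Z)\tau_2 .
\]
By \eqref{kin}, $\dd D_t\psi=\Re(z_\al D_t\bar v)+\Re(\bar vv_\al)$. Differentiating the second equation in \eqref{WW0} with respect to $\al$ therefore gives $\Re Z=\ell^{-1}\ta_{\al\al}$. By \eqref{tau},
\[
\dd[\ta]=\dd^2\tau_2+\ta_{\al\al}\tau_1+\ta_\al^2\tau_2 .
\]
The terms with $\tau_1$ cancel. We obtain \eqref{good} with $a_0=-\ell^{-2}\Im Z-\ell^{-3}\ta_\al^2$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:NF}}
We write $\equiv$ for equality modulo $\G^1$.

\emph{Step 1: a complex unknown.} Let $c=\ell^{-3/2}$ and $a=a_0/(2c)$. Set
\[
p=c^{1/2}|D|^{1/2}n,\qquad q=c^{-1/2}\omega,\qquad u=p+iq\in\G^0 .
\]
By Lemma \ref{LEM:good},
\begin{equation}\label{u}
u\equiv I_\ell\uu-i\ell^{3/4}\Re T_{\bar v}(z-\al).
\end{equation}
From \eqref{good} and Lemma \ref{LEM:para}\,(iv),
\begin{align*}
\dot p&\equiv c|D|^{3/2}q-T_bp_\al-\tfrac32T_{b_\al}p+\frac{\dot c}{2c}p,\\
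\dot q&\equiv-c|D|^{3/2}p-T_bq_\al-\frac{\dot c}{2c}q-2T_a|D|^{-1/2}p .
\end{align*}
Equivalently,
\[
\dot u\equiv Lu+\big(T_{f_0}+T_{f_1}|D|^{-1/2}\big)\bar u,
\]
where $f_0=\frac{\dot c}{2c}-\frac34b_\al$, $f_1=-ia$, and
\[
L=-ic|D|^{3/2}-T_b\dd-\tfrac34T_{b_\al}-iT_a|D|^{-1/2}.
\]

\emph{Step 2: removing $\bar u$.} Let
\[
Q=\frac i{2c}\big(T_{f_0}+T_{f_1}|D|^{-1/2}\big)|D|^{-3/2},\qquad u_1=u+Q\bar u .
\]
The operators $Q$, $\dot Q$, and $[Q,T_b\dd]$ have order $-\frac32$, while $[Q,|D|^{3/2}]$ has order $-1$. Hence
\[
\dot Q\bar u+Q\dot{\bar u}-LQ\bar u\equiv2icQ|D|^{3/2}\bar u=-\big(T_{f_0}+T_{f_1}|D|^{-1/2}\big)\bar u .
\]
Thus $u_1\equiv u$ and $\dot u_1\equiv Lu_1$.

\emph{Step 3: the skew-adjoint part.} Let $\mathsf B=-T_b\dd-iT_a|D|^{-1/2}$, with adjoint $\mathsf B^*$ in $L^2$. Define
\[
A=-ic|D|^{3/2}+\tfrac12|D|^{-s}(\mathsf B-\mathsf B^*)|D|^s .
\]
Then $(Ah,h)_s=0$. Since $a$ and $b$ are real, Lemma \ref{LEM:para} gives
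\begin{equation}\label{AL}
A=L+\big(s+\tfrac14\big)T_{b_\al}+O(-1).
\end{equation}
In particular, replacing $s$ by $r$ changes $A$ by an operator of order $0$. This proves (b).

\emph{Step 4: the correction.} We look for
\[
w=Mu_1,\qquad M=1+T_{\beta_1}\sg|D|^{-1/2}+T_{\beta_2}|D|^{-1},
\]
with $\beta_1,\beta_2\in\A$. Then $\dot w\equiv Lw+(\dot M+[M,L])u_1$. In view of \eqref{AL}, it suffices to arrange that
\begin{equation}\label{hom}
\dot M+[M,L]=\big(s+\tfrac14\big)T_{b_\al}M+O(-1).
\end{equation}
Let primes denote $\dd$. By Lemma \ref{LEM:para},
\begin{align*}
[M,-ic|D|^{3/2}]&=\tfrac32c\,T_{\beta_1'}+\tfrac32c\,T_{\beta_2'}\sg|D|^{-1/2}+O(-1),\\
[M,-T_b\dd]&=T_{b\beta_1'+\frac12b'\beta_1}\sg|D|^{-1/2}+O(-1),\\
\dot M&=T_{\dot\beta_1}\sg|D|^{-1/2}+O(-1).
\end{align*}
The other two terms of $L$ commute with $M$ up to $O(-1)$. So \eqref{hom} holds provided that
\[
\tfrac32c\,\beta_1'=\big(s+\tfrac14\big)b',\qquad
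\tfrac32c\,\beta_2'=\big(s-\tfrac14\big)b'\beta_1-b\beta_1'-\dot\beta_1 .
\]
We solve the first equation by
\[
\beta_1=\frac{4s+1}{6c}\,\Pi b .
\]
With this choice, $b'\beta_1$ and $b\beta_1'$ are derivatives of periodic functions, and $\dot\beta_1$ has mean zero. The second equation therefore has a mean-zero solution $\beta_2\in\A$.

We have shown that $R:=\dot w-Aw\in\G^1$. By \eqref{u} and \eqref{Lambda}, we also have $w-\Lambda_s\in\G^1$ and $w-I_\ell\uu\in\G^{1/2}$.

Finally, consider the dependence on $s$. Steps 1 and 2 do not involve $s$. The functions $\beta_1,\beta_2$ are polynomials in $s$ with coefficients in $\A$. The number of derivatives of the coefficients needed in Lemma \ref{LEM:para} depends neither on $s$ nor on the Sobolev index. Hence one $r_0$ serves for all $s$, and the bounds are locally uniform in $s$. \qed

\section{Singularity of the Gaussian random sea}\label{SEC:sing}

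We prove Theorem \ref{THM:2}. The rate at which the Sobolev norms blow up at the regularity $s-\frac12$ is conserved by the flow. On typical samples of $\nu_s$, this rate equals an explicit function of the surface, and that function is not conserved. Detecting singularity by a high frequency limit, outside countably many times, is in the spirit of \cite{CT}.

Let $\eps_j=1/j$ and $r_j=s-\frac12-\eps_j$. Whenever the limit exists and is finite, set
\[
\mathcal J(\uu)=\lim_{j\to\infty}\eps_j\|I_\ell\uu\|_{r_j}^2
=\lim_{j\to\infty}\eps_j\Big(\ell^{5/2}\|\ta\|_{r_j-\frac12}^2+\ell^{3/2}\|\psi\|_{r_j}^2\Big).
\]

\begin{lemma}\label{LEM:J}
If $\mathcal J$ is defined at one point of a solution, then it is defined and constant along that solution.
\end{lemma}

\begin{proof}
We work on a compact time interval. For $\s\le r<s-\frac12$, let $w_r,A_r,R_r$ be given by Proposition \ref{PROP:NF} with $r$ in place of $s$. By \eqref{sigma}, $r\le\s+\frac12$. So $R_r$ and $w_r-I_\ell\uu$ are bounded in $H_0^r$ along the solution, uniformly in $r$.

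Regard $\dot w_r=A_rw_r+R_r$ as a linear equation with given coefficients. Its Galerkin approximations converge to $w_r$ in $H_0^{\s_0}$, as in Proposition \ref{PROP:local}. Since $A_r$ is skew-adjoint for $(\cdot,\cdot)_r$, they give $\|w_r(t)\|_r\le\|w_r(t')\|_r+C$ for any two times $t,t'$. Therefore
\[
\|I_\ell\uu(t)\|_r\le\|I_\ell\uu(t')\|_r+C,
\]
with $C$ independent of $r$. Take $r=r_j$, multiply by $\eps_j^{1/2}$, and exchange $t$ and $t'$.
\end{proof}

For a graph $y=\eta(x)$, let $J=(1+\eta_x^2)^{1/2}$, so that $\ell=\av J$. Define
\[
\mathcal I(\eta)=\av J^{2s-\frac12}\,\av{J^{-2s-1}+J^{2-2s}} .
\]

\begin{lemma}\label{LEM:I}
For $\nu_s$-almost every state, $\mathcal J=\mathcal I$ and $\dot{\mathcal I}\ne0$.
\end{lemma}

\begin{proof}
Let $x=\chi(\al)$ be the constant speed parametrization. Then $\chi'=(\ell/J)\circ\chi$, and $\chi-\al\in H^r$ for all $r<s$. Up to constants, $\ta$ and $\psi$ have the form $\Theta(f)\circ\chi$, where $f$ is a stationary Gaussian field with $\mathbb E|\widehat f(k)|^2=|k|^{-1-2\gamma}$. The two cases are
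\[
(f,\Theta,\gamma)=(\eta_x,\arctan,s-1)\qquad\text{and}\qquad(f,\Theta,\gamma)=(\varphi,\mathrm{id},s-\tfrac12).
\]

The function $(|D|^{\gamma-\eps}f)^2$ has expectation $\sum_{k\neq0}|k|^{-1-2\eps}=\eps^{-1}+O(1)$. By Wick's formula, each of its Fourier coefficients has a variance bounded uniformly in $\eps$. Since $\sum\eps_j^2<\infty$, it follows that almost surely
\begin{equation}\label{LLN}
\eps_j\big(|D|^{\gamma-\eps_j}f\big)^2dx\longrightarrow dx
\end{equation}
weakly as positive measures.

We claim that, almost surely, as $r\uparrow\gamma$,
\begin{equation}\label{comp}
\big\||D|^r\big(\Theta(f)\circ\chi\big)-(\chi')^r\,\big(\Theta'(f)|D|^rf\big)\circ\chi\big\|_{L^2}=O(1).
\end{equation}
Choose an even integer $d$ with $1<\gamma-d\le3$. By the chain rule, $\dd^d(\Theta(f)\circ\chi)$ is the sum of $(\chi')^d(\Theta'(f)f^{(d)})\circ\chi$ and of terms containing at most $d-1$ derivatives of $f$ and $d$ derivatives of $\chi$ in each factor. The latter terms lie in the algebra $H^{\gamma-d}$. We apply $|D|^{r-d}$ to the main term. The product and change of variables rules for pseudodifferential operators give the second term in \eqref{comp}, with an error $\les\|f\|_{H^{r-1}}$. As $r-d\le3$, the constant involves only a fixed number of derivatives of $\chi$ and $\Theta'(f)$, and these are bounded if $s_0$ is large. This proves \eqref{comp}.

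From \eqref{LLN}, \eqref{comp}, and $d\al=(J/\ell)\,dx$, we obtain
\[
\eps_j\|\Pi(\Theta(f)\circ\chi)\|_{\gamma-\eps_j}^2\longrightarrow\big\langle(\ell/J)^{2\gamma-1}\Theta'(f)^2\big\rangle .
\]
The limits in the two cases are $\ell^{2s-3}\av{J^{-2s-1}}$ and $\ell^{2s-2}\av{J^{2-2s}}$. Hence $\mathcal J=\mathcal I$.

Next, $\eta_t=G(\eta)\varphi$ up to a constant, where $G(\eta)$ is the Dirichlet--Neumann operator. This operator is symmetric and its kernel consists of the constants. Therefore
\[
\dot{\mathcal I}=-\big\langle\varphi\,G(\eta)\,\partial_xH(\eta_x)\big\rangle,
\]
where, for positive constants $C_1,C_2$ depending on $\eta$,
\[
H(p)=\frac d{dp}\Big(C_1(1+p^2)^{\frac12}+C_2(1+p^2)^{-s-\frac12}+C_2(1+p^2)^{1-s}\Big).
\]
The fields $\eta$ and $\varphi$ are independent. Given $\eta$, the variable $\dot{\mathcal I}$ is thus a nondegenerate Gaussian unless $H(\eta_x)$ is constant. In that case the constant is $H(0)=0$, because $\eta_x$ vanishes somewhere. The analytic function $H$ has isolated zeros, so $\eta_x$ vanishes identically. This event has probability zero.
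\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Let $\Sigma$ be the set of states with $\Re z_\al>0$ for which $\mathcal J=\mathcal I$ and $\dot{\mathcal I}\ne0$. It is Borel, and $\nu_s(\Sigma)=1$ by Lemma \ref{LEM:I}.

Suppose that a solution is in $\Sigma$ at time $t_0$. For $t\ne t_0$ close to $t_0$, the surface is still a graph. By Lemma \ref{LEM:J},
\[
\mathcal I(t)\ne\mathcal I(t_0)=\mathcal J(t_0)=\mathcal J(t).
\]
So the visit at $t_0$ is isolated.

Consequently, the Borel set $\{(\uu,t):\uu\in\DD_t,\ \Phi(t)\uu\in\Sigma\}$ has a countable section over each $\uu$. By the Lusin--Novikov theorem, it is a countable union of graphs of Borel functions $\uu\mapsto t$. The image of $\nu_s$ under each of these functions has at most countably many atoms. For every other $t$, we have $\nu_s(\{\uu\in\DD_t:\Phi(t)\uu\in\Sigma\})=0$, which is the asserted singularity.

The same argument applies to $\rho_s$. With Theorem \ref{THM:1}, it gives $\rho_s(\Sigma\cap\DD_{-t})=0$ along a sequence $t\downarrow0$. The sets $\DD_{-t}$ increase to $\OO^\s$, so $\rho_s(\Sigma)=0$.
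\end{proof}

\end{document}
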